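\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,mathtools}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\og}{\overline g}
\newcommand{\oG}{\overline G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bt}{\mathbf t}
\newcommand{\bv}{\mathbf v}
\newcommand{\bT}{\mathbf T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sE}{\mathsf E}
\newcommand{\sq}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\gl}{\mathrm{gl}}
\def\d{\partial}
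\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\title[Almost duality and quantization of the second bracket]{Almost duality for cohomological field theories and quantization of the second Poisson bracket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every homogeneous cohomological field theory, semisimple or not, a dual theory that extends Dubrovin's almost duality to all genera. We prove that the two theories have the same double ramification hierarchy, and that the first Poisson bracket of the dual theory is the Poisson pencil of the original one. This gives Darboux coordinates for the pencil and a quantization of the hierarchy with respect to it by explicit Hodge integrals. The proof rests on a recursion relation for the $\lambda_g$-integrals of an arbitrary homogeneous theory.
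\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

A cohomological field theory (CohFT) gives rise to two integrable systems, the Dubrovin--Zhang hierarchy~\cite{DZ01} and the double ramification (DR) hierarchy~\cite{Bur15}. They are now known to be Miura equivalent~\cite{BLS24,BSS25}. On the DR side the first Hamiltonian structure is well understood. Its operator $K_1$ is constant, and integrals over the DR cycle provide commuting quantum Hamiltonians for it~\cite{BR16}.\\

For a homogeneous CohFT, Buryak, Rossi, and Shadrin~\cite{BRS21} wrote down an operator $K_2$ and conjectured that it is a second Hamiltonian structure. This was confirmed up to genus $1$ in~\cite{BB21}, for semisimple CohFTs in~\cite{BR24} with the help of~\cite{LWZ21}, and for certain lifts of semisimple theories in~\cite{CMS26}. For the trivial CohFT, $K_2$ is the Virasoro bracket, and for the $r$-spin theories it is a classical $W$-algebra. It is with respect to this bracket that the corresponding hierarchies are quantized in conformal field theory~\cite{BLZ96,FF96}. The results just quoted leave two questions open. What is the meaning of $K_2$ in terms of the moduli spaces of curves? And can the hierarchy of a general CohFT be quantized with respect to it?\\

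In genus $0$ the first question was answered by Dubrovin~\cite{Dub04}. The second metric of a Dubrovin--Frobenius manifold is the first metric of another solution of the WDVV equations, the \emph{almost dual} one, whose unit is not flat. See~\cite{BCR12} for the role of this duality in the integrable hierarchy of local $\mathbb{CP}^1$.\\

In this paper we extend the almost duality to all genera, with no semisimplicity assumption. Given a homogeneous CohFT $c$, we construct a CohFT $c^\kappa$ depending on a parameter $\kappa$. We prove that \emph{the DR hierarchy of $c^\kappa$ is the DR hierarchy of $c$, written in Darboux coordinates for $K_1+\kappa K_2$} (Theorem~\ref{theorem:duality}). So the second bracket of $c$ is the first bracket of another CohFT, and the conjecture of~\cite{BRS21} is one consequence. More importantly, the quantum DR hierarchy of $c^\kappa$ then \emph{quantizes the hierarchy of $c$ with respect to the pencil} (Theorem~\ref{theorem:quantization}). In general $\kappa$ is a formal parameter. For Gromov--Witten theories over the Novikov ring, and for all CohFTs whose Euler field vanishes at the origin, it can take any complex value. We do not extend the quantization across the locus where the bracket degenerates.\\

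The geometric input is a recursion relation for the $\lambda_g$-integrals of any homogeneous CohFT (Theorem~\ref{theorem:lambdag}). For the trivial CohFT it is the $\lambda_g$ formula~\cite{GP98,FP03}, and for the degree zero theory of $\mathbb{CP}^1$ it is Faber's formula for the $\lambda_g\lambda_{g-1}$-integrals~\cite{Fab99}. A generalization of the $\lambda_g$ formula in the form of Virasoro-type constraints was proposed by Wang~\cite{Wan24}. Our relation has instead the form of a two-point topological recursion.\\

The proof uses several known ideas. The Gromov--Witten classes of an elliptic curve are traces over a Fock space~\cite{OkP06,OP18}, and we extract $\lambda_g$ from them by the holomorphic anomaly equation of Oberdieck and Pixton~\cite{OP18}. The passage to the hierarchy is modelled on Givental's proof of the genus $0$ Virasoro constraints~\cite{Giv04}. The dual CohFT is a Gamma function twist similar to those of Coates and Givental~\cite{CG07}. In rank one it is, up to a translation, the triple Hodge class of the Hodge--BGW correspondence~\cite{YZ21}, and in that rank the comparison of the Virasoro and Givental groups is due to Alexandrov~\cite{Ale21}. We do not assume the Virasoro constraints for $c$ in positive genus.

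\subsection*{Organization of the paper}
In Section~\ref{section:main} we define the dual CohFT and state the results. The recursion for the $\lambda_g$-integrals is proved in Section~\ref{section:lambdag} and transferred to integrals over the DR cycle in Section~\ref{section:DR}. In Section~\ref{section:duality} we prove the duality and the quantization theorems. Section~\ref{section:examples} contains examples, one of which shows that the results fail for partial CohFTs.

\subsection*{Notation and conventions}
Repeated upper and lower Greek indices are summed over. The metric $\eta$ is used to identify the state space $V$ with its dual, and a star denotes the adjoint operator. Coefficients lie in a commutative $\mbC$-algebra $\Bbbk$, for instance $\mbC$ or a Novikov ring. As in~\cite{BRS21}, we write the formulas for a purely even $V$. For a $\mbZ/2$-graded $V$, which is needed for targets with odd cohomology, one uses the Koszul sign rule and reads traces as supertraces.


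\section{The dual cohomological field theory and the main results}\label{section:main}

\subsection{Cohomological field theories}

Let $V$ be a finite dimensional vector space with a metric $\eta$ and a vector $e$. A \emph{CohFT without unit} is a system of $S_n$-equivariant maps $c_{g,n}\colon V^{\otimes n}\to H^{\mathrm{even}}(\oM_{g,n})\otimes\Bbbk$, $2g-2+n>0$, whose pull-backs under the separating and the nonseparating gluing maps are given by contraction with $\eta^{-1}$. It is a \emph{CohFT} if, in addition, the insertion of $e$ is the pull-back under the forgetful map $\pi$ and $c_{0,3}(a\otimes b\otimes e)=\eta(a,b)$.

A CohFT is \emph{homogeneous} if there are a grading of $V$ with $\deg e=0$, a homogeneous basis $e_\alpha$ of degrees $q_\alpha$, a vector $r=r^\alpha e_\alpha$, and a number $\delta$ such that
\begin{equation}\label{eq:homogeneity}
\Deg c_{g,n}(\otimes_ie_{\alpha_i})+\pi_*c_{g,n+1}(\otimes_ie_{\alpha_i}\otimes r)=\Big(\sum_iq_{\alpha_i}+\delta(g-1)\Big)c_{g,n}(\otimes_ie_{\alpha_i}),
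\end{equation}
where $\Deg$ multiplies $H^i$ by $i/2$. Define operators $\mu$ and $U$ on $V$ by
$$
\mu e_\alpha=\mu_\alpha e_\alpha,\quad\mu_\alpha\coloneqq q_\alpha-\tfrac\delta2,\qquad\eta(Ua,b)\coloneqq c_{0,3}(a\otimes b\otimes r).
$$
Then $\mu^*=-\mu$, $U^*=U$, and $Ue=r$. The product of the associated Dubrovin--Frobenius manifold is denoted by $\circ$, and its Euler field by $E=\sum_\alpha((1-q_\alpha)u^\alpha+r^\alpha)e_\alpha$.

We use two standard operations on CohFTs without unit, in the conventions of~\cite[Section~2]{PPZ15}. A series $R\in1+z\End(V)[[z]]$ with $R(z)R^*(-z)=1$ defines a CohFT $R.c$. It is the sum over stable graphs with $c$ at the vertices, $R^{-1}(\psi)$ at the legs, and
$$
\frac{1-R^{-1}(\psi')\otimes R^{-1}(\psi'')}{\psi'+\psi''}\,\eta^{-1}
$$
at the edges. A series $\bT\in zV[[z]]$ divisible by a formal parameter defines the translation
$$
(\bT.c)_{g,n}(\,\cdot\,)\coloneqq\sum_{m\ge0}\frac1{m!}\pi_{m*}\,c_{g,n+m}\big(\,\cdot\otimes\bT(\psi_{n+1})\otimes\dots\otimes\bT(\psi_{n+m})\big).
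$$

\subsection{The classical and the quantum DR hierarchy}

We use the formalism of differential polynomials, local functionals, and Miura transformations from~\cite{BRS21}. In particular, the standard degree is defined by $\deg\d_x=1$ and $\deg\eps=-1$. Put
$$
\cH\coloneqq V((z)),\qquad\cH_+\coloneqq V[[z]],\qquad\cH_-\coloneqq z^{-1}V[z^{-1}],\qquad\omega(\ba,\bb)\coloneqq\res_{z=0}\eta(\ba(-z),\bb(z)).
$$
The projection of $\ba\in\cH$ to $\cH_+$ is denoted by $\ba_+$. In the presence of formal parameters, these spaces are completed with respect to them.

The class $\lambda_g\DR_g(a_1,\dots,a_n)$ is a homogeneous polynomial of degree $2g$ in the $a_i$. Let $\bt=\sum_{d\ge0}t_dz^d$, where $t_d=t_d^\alpha(x)e_\alpha$ are fields. For a CohFT without unit define
\begin{equation}\label{eq:G}
G(\bt)\coloneqq\sum_{g,n}\frac{\eps^{2g}}{n!}\int dx\int_{\oM_{g,n}}\lambda_g\DR_g(\d_1,\dots,\d_n)\,c_{g,n}\big(\bt(\psi_1)\otimes\dots\otimes\bt(\psi_n)\big),
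\end{equation}
where $\d_i$ is the operator $\d_x$ acting on the $i$-th factor. The Hamiltonian $\og_{\alpha,d}$, $d\ge0$, of the \emph{DR hierarchy} is the derivative of $G$ in the constant direction $z^de_\alpha$ at the point $\bt=u(x)$. We also put $\og\coloneqq G(u)$ and $\og_{\alpha,-1}\coloneqq\int\eta(u,e_\alpha)dx$. For $\ba=\sum a^\alpha_dz^de_\alpha\in\cH$ let
$$
\og_\ba\coloneqq\sum_{d\ge-1}a^\alpha_d\,\og_{\alpha,d},\qquad P_\ba\coloneqq\eta^{\alpha\beta}\frac{\delta\og_\ba}{\delta u^\alpha}e_\beta .
$$
The functionals $\og_\ba$ commute with respect to the operator $K_1\coloneqq\d_x$, and they generate the flows $u_t=\d_xP_\ba$. Let $\Omega$ be the linearization of the gradient of $\og$. It is a differential operator acting on $V$-valued functions. For a homogeneous CohFT the operator of~\cite{BRS21} is, in our notation,
\begin{equation}\label{eq:K2}
K_2\coloneqq\d_x\,\Omega\,\big(\tfrac12+\mu\big)+\big(\tfrac12-\mu\big)\,\Omega\,\d_x+U\d_x+\d_x\,[\Omega,x]\,\d_x .
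\end{equation}
At $\eps=0$ its leading term is $(E\circ)\d_x$.

The \emph{quantum DR hierarchy}~\cite{BR16} is defined in the Weyl algebra of the Fourier modes $p^\alpha_k$ of the field, with $[p^\alpha_k,p^\beta_j]=i\hbar k\eta^{\alpha\beta}\delta_{k+j,0}$. Its Hamiltonians are the local functionals
\begin{equation}\label{eq:quantum}
\oG_{\alpha,d}\coloneqq\sum_{g,n}\frac{(i\hbar)^g}{n!}\sum_{k_1+\dots+k_n=0}\left(\int_{\DR_g(0,k_1,\dots,k_n)}\Lambda\Big(\frac{-\eps^2}{i\hbar}\Big)\psi_1^d\,c_{g,n+1}(e_\alpha\otimes\otimes_je_{\alpha_j})\right){:}\prod_jp^{\alpha_j}_{k_j}{:},
\end{equation}
where $\Lambda(s)\coloneqq\sum_js^j\lambda_j$ and the normal ordering moves the modes with $k>0$ to the right. At $\hbar=0$ they are equal to $\og_{\alpha,d}$. We put $\oG_{\alpha,-1}\coloneqq\og_{\alpha,-1}$ and define $\oG_\ba$ by linearity.

\subsection{The dual theory}

From now on $c$ is a homogeneous CohFT. For $s\in\mbC$ consider the operator
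$$
D_s\coloneqq z^2\d_z+z(\mu+s)+U
$$
on $\cH$. With adjoints taken with respect to $\omega$, we have
\begin{equation}\label{eq:D}
z^*=-z,\qquad D_s^*=D_{2-s},\qquad zD_sz^{-1}=D_{s-1},\qquad[z^{-1},D_s]=1.
\end{equation}
So $D_s$ and $z^{-1}$ commute like $y$ and $\d_y$. Let $f(y)\d_y$, $f\in\kappa y^2\mbQ[[\kappa y]]$, be the vector field whose time one flow is $y\mapsto\kappa^{-1}\log(1+\kappa y)$, and put
$$
W\coloneqq\exp\big(f(D_{3/2})z^{-1}\big).
$$
By~\eqref{eq:D} the exponent is skew-adjoint, so $W$ is symplectic. By the chain rule,
\begin{equation}\label{eq:W}
Wz^{-1}W^{-1}=(1+\kappa D_{3/2})z^{-1}.
\end{equation}

\begin{lemma}\label{lemma:R}
There is a unique $R\in1+z\End(V)[[z]]$, with coefficients in $\Bbbk[[\kappa]]$, such that $R^{-1}\cH_-=W^{-1}\cH_-$. It satisfies $R(z)R^*(-z)=1$ and $R=1+O(\kappa)$.
\end{lemma}
\begin{proof}
The subspace $\cH'\coloneqq W^{-1}\cH_-$ is isotropic. It is complementary to $\cH_+$, because $W=1+O(\kappa)$. The right-hand side of~\eqref{eq:W} preserves $\cH_-$, so $z^{-1}\cH'\subset\cH'$. For $b\in V$ we must define $z^{-1}R^{-1}(z)b$ as the unique element of $\cH'$ in $z^{-1}b+\cH_+$. Then $R^{-1}\cH_-\subset\cH'$, and the two subspaces coincide since both are complementary to $\cH_+$. The isotropy of $\cH'$ says that $\eta(R^{-1}(-z)b,R^{-1}(z)b')$ does not depend on $z$.
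\end{proof}

Put $\Phi\coloneqq WR^{-1}$ and $\Psi\coloneqq z^{-1}\Phi z$. The operator $\Phi$ is symplectic and $\Phi\cH_-=\cH_-$. Since $R$ commutes with $z$, Equation~\eqref{eq:W} gives
\begin{equation}\label{eq:Phi}
(1+\kappa D_{3/2})\Psi=\Phi,\qquad z\Phi z^{-1}=(1+\kappa D_{1/2})\Phi .
\end{equation}

\begin{definition}
Let $\bv\coloneqq(\Phi^{-1}e)_+$ and $\bT\coloneqq z(Re-\bv)$. The \emph{dual} of $c$ is the CohFT without unit
$$
c^\kappa\coloneqq\bT.R.c
$$
over $\Bbbk[[\kappa]]$. Its classical and quantum Hamiltonians are denoted by $\og^\kappa_\ba$ and $\oG^\kappa_\ba$, and its fields by $w^\alpha$.
\end{definition}

The series $R$ and $\bT$ depend only on $\mu$, $U$, and $e$. Closed formulas for $r=0$ are given in Section~\ref{subsection:closed}.

\subsection{Main results}

\begin{theorem}\label{theorem:duality}
For any homogeneous CohFT there is a Miura transformation $u=w+O(\kappa)$ over $\Bbbk[[\kappa]]$ with the following properties.
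\begin{enumerate}
\item It takes the constant operator $\d_x$ in the variables $w$ to the operator $K_1+\kappa K_2$ in the variables $u$.
\item It takes $\og^\kappa_\ba[w]$ to $\og_{\Psi\ba}[u]$ for all $\ba\in\cH$.
\item At $\eps=0$ it identifies the metric and the product defined by the genus $0$ part of $c^\kappa$ with the almost dual ones,
$$
\eta\big((e+\kappa E)^{-1}\circ X,Y\big)\qquad\text{and}\qquad(e+\kappa E)^{-1}\circ X\circ Y.
$$
\end{enumerate}
\end{theorem}

In particular, $K_2$ is Poisson and compatible with $K_1$. Together with Proposition~\ref{proposition:recursion} below, this is the conjecture of~\cite{BRS21}.

By a \emph{quantization} of the DR hierarchy with respect to a Poisson operator $K$ we mean a Miura transformation that brings $K$ to the form $\d_x$, together with pairwise commuting local functionals in the Weyl algebra of the new variables that are equal to the Hamiltonians $\og_{\alpha,d}$ at $\hbar=0$. We call a CohFT \emph{graded} if either $\Bbbk=\mbC$ and $r=0$, or it is the Gromov--Witten theory of a smooth projective variety over its Novikov ring, with $r=c_1$.

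\begin{theorem}\label{theorem:quantization}
For any homogeneous CohFT the functionals $\oG^\kappa_{\Psi^{-1}z^de_\alpha}$, $d\ge-1$, give a quantization of the DR hierarchy with respect to $K_1+\kappa K_2$. If the CohFT is graded, then $\kappa$ can be specialized to any complex number, and the hierarchy has a quantization with respect to $K_2-\lambda K_1$ for every $\lambda\ne0$.
\end{theorem}

\begin{remark}
In the graded case $U$ is nilpotent modulo the Novikov variables. Thus the theorem covers all the brackets of the pencil that are nondegenerate at the origin. Note also that $K_2-\lambda K_1$ is the operator $K_2$ itself, expanded at the point $-\lambda e$.
\end{remark}

Both theorems are derived from a property of the potential
$$
F(\bt)\coloneqq\sum_{g,n}\frac{\sigma^g}{n!}\int_{\oM_{g,n}}\lambda_g\,c_{g,n}\big(\bt(\psi_1)\otimes\dots\otimes\bt(\psi_n)\big).
$$
We write $F'(\ba)$ and $F''(\ba,\bb)$ for its derivatives in the directions $\ba,\bb\in\cH_+$.

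\begin{theorem}\label{theorem:lambdag}
For any homogeneous CohFT and all $\ba,\bb\in\cH_+$ we have
\begin{equation}\label{eq:lambdag}
F''(D_1\ba,\bb)-F''(\ba,D_1\bb)=F''(\ba,e_\alpha)\,\eta^{\alpha\beta}\,F''(\mu e_\beta,\bb).
\end{equation}
\end{theorem}


\section{Proof I: the elliptic curve and the $\lambda_g$-integrals}\label{section:lambdag}

\subsection{Lagrangian submanifolds}

A \emph{test algebra} is a commutative $\Bbbk$-algebra $B$ with a derivation $\d_x$, which is complete with respect to a $\d_x$-invariant ideal $\fm$ containing the formal parameters. Let $\cH(B)$ be the space of series $\sum_{k\in\mbZ}f_kz^k$, where $f_k\in V\otimes B$ and $f_k\to0$ as $k\to-\infty$.

Let $\cG$ be one of the functionals $G$ and $\int F\,dx$, or the functional~\eqref{eq:Gtau} below. Put $\cG_d\coloneqq\eta^{\alpha\beta}\frac{\delta\cG}{\delta t^\alpha_d}e_\beta$. Following~\cite{Giv04}, let $\cL(\cG)\subset\cH(B)$ be the set of points
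\begin{equation}\label{eq:J}
J=-ze+\bt+\sum_{d\ge0}(-z)^{-d-1}\cG_d(\bt),\qquad t_d\in V\otimes\fm .
\end{equation}
The series converge for dimension reasons. The tangent space $\cT_J$ consists of the vectors
$$
\iota_J(\ba)\coloneqq\ba+H_J\ba,\qquad\ba\in\cH_+(B),
$$
where the Hessian $H_J\colon\cH_+(B)\to\cH_-(B)$ is a differential operator of finite order modulo each power of $\fm$. When we multiply by $x$, we adjoin to $B$ an element $x$ with $\d_xx=1$ and complete.

In the rest of this section $\cG=\int F\,dx$. Then $H_J$ has order zero, the space $\cT_J$ is its own $\omega$-orthogonal, and $\omega(\iota_J(\ba),\bb)=F''(\ba,\bb)$ for $\bb\in\cH_+$. From~\eqref{eq:J} we also get
\begin{equation}\label{eq:defect}
\omega(z\iota_J(\ba),\iota_J(\bb))=-F''(z\ba,\bb)-F''(\ba,z\bb)+F''(\ba,e_\alpha)\eta^{\alpha\beta}F''(e_\beta,\bb).
\end{equation}

\subsection{Operators on the Fock space}

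Let $\bt$ be independent of $x$, and define
$$
\sG(\bt)\coloneqq\sum_{\substack{g,n\ge0\\m\ge2}}\frac{(i\hbar)^g}{n!\,m!}\sum_{\substack{k_1,\dots,k_m\ne0\\\sum k_j=0}}\left(\int_{\DR_g(0^n,k_1,\dots,k_m)}c_{g,n+m}\big(\otimes_{l=1}^n\bt(\psi_l)\otimes\otimes_je_{\alpha_j}\big)\right){:}\prod_jp^{\alpha_j}_{k_j}{:},
$$
omitting the unstable term. Let $\sG_\ba$ be the derivative of $\sG$ in the direction $\ba\in\cH_+$. These operators act on the Fock space of polynomials in the variables $p^\alpha_{-k}$, $k>0$. They commute with the energy operator $L$, which gives weight $k$ to $p^\alpha_{-k}$ and has eigenspaces of finite rank.

We recall an identity from~\cite{BSSZ15,BR16}. Let $a_1,\dots,a_n$ be integers with zero sum, some of which may vanish. Consider the class on $\oM_{g,n+2}$ given by
\begin{equation}\label{eq:BSSZ}
\sum\frac{k_1\cdots k_m}{m!}\gl_*\big(\DR_{g_1}(0,a_{I_1},k_1,\dots,k_m)\boxtimes\DR_{g_2}(0,a_{I_2},-k_1,\dots,-k_m)\big),
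\end{equation}
where $I_1\sqcup I_2=\{1,\dots,n\}$, $m\ge1$, $k_j>0$, $g_1+g_2+m-1=g$, and $\gl$ glues the $m$ pairs of points. This class is invariant under the transposition of the two distinguished points of weight $0$. (Both orders arise by degenerating the same relative class of $(\mathbb{CP}^1,0,\infty)$ with two point conditions.)

Multiply~\eqref{eq:BSSZ} by the CohFT and by $\psi$-classes at the points of weight $0$. By the gluing axioms and Wick's formula, the result is the commutation relation
\begin{equation}\label{eq:commute}
[\sG_\ba,\sG_\bb]=0.
\end{equation}
This is the argument of~\cite{BR16}, and it does not use the unit. Applied to the product of the Hodge class $\Lambda$ with any CohFT without unit, it shows that the Hamiltonians~\eqref{eq:quantum} commute.

Let $\widehat\mu\coloneqq\sum_{\alpha,\,k>0}\mu_\alpha p^\alpha_{-k}\frac{\d}{\d p^\alpha_{-k}}$. Since $\mu^*=-\mu$, we have $[\widehat\mu,p^\alpha_k]=\mu_\alpha p^\alpha_k$ for all $k\ne0$. Put $\ell\coloneqq z^{-1}D_0=z\d_z+\mu+U/z$, and let $\cE$ be the derivative along the vector field
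$$
(\ell J)_+=(z\d_z+\mu)\bt+(U\bt/z)_+-\big(1-\tfrac\delta2\big)ze-r.
$$

\begin{lemma}\label{lemma:Euler}
The operator $\cE\sG+\sG+[\widehat\mu,\sG]$ does not depend on $\bt$. Moreover, $\ell J\in\cT_J$.
\end{lemma}
\begin{proof}
Consider a coefficient of $\sG$ with insertions $\psi_l^{d_l}e_{\beta_l}$, $1\le l\le n$, and $e_{\alpha_j}$, $1\le j\le m$. Put $\chi\coloneqq2g-2+n+m$. Only the part of the CohFT of degree $\chi-1-\sum d_l$ contributes to it. By~\eqref{eq:homogeneity}, replacing the CohFT by $\pi_*c(\,\cdot\otimes r)$ multiplies this coefficient by
\begin{equation}\label{eq:factor}
\sum_l(d_l+\mu_{\beta_l})+\big(\tfrac\delta2-1\big)\chi+\sum_j\mu_{\alpha_j}+1.
\end{equation}
Now recall that adding a point of weight $0$ pulls back the DR cycle. The term $(z\d_z+\mu)\bt$ of $\cE$ gives the first summand in~\eqref{eq:factor}. The term $-(1-\frac\delta2)ze$ gives the second one, by the dilaton equation. By the pull-back formula for the $\psi$-classes, the terms $(U\bt/z)_+-r$ together insert $-\pi_*c(\,\cdot\otimes r)$. So $\cE$ multiplies the coefficient by $-1-\sum_j\mu_{\alpha_j}$. The only unstable contribution has $(g,n,m)=(0,0,2)$, and it does not depend on $\bt$.

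The same computation with $m=0$ and with $\lambda_g$ in place of the DR cycle gives
$$
\cE F=-F-\tfrac12\eta(Ut_0,t_0)+\mathrm{const}.
$$
Differentiating in a direction $\bb=\sum b_dz^d$ and using $\ell^*=-\ell-1$, we get
$$
F''((\ell J)_+,\bb)=-F'\big((\ell\bb+\bb)_+\big)-\eta(t_0,Ub_0)=-\omega(J,\ell\bb+\bb)=\omega(\ell J,\bb).
$$
This means that $\ell J\in\cT_J$.
\end{proof}

\subsection{Classes of the elliptic curve}

Let $\cC_g(\gamma_1,\dots,\gamma_n)\in H^*(\oM_{g,n})[[\sq]]$ be the generating series of the Gromov--Witten classes of an elliptic curve. Its constant term is $(-1)^g\lambda_g\int\gamma_1\cdots\gamma_n$. We need three results of Oberdieck and Pixton~\cite[Theorems~2 and~3 and Section~1]{OP18}.
\begin{enumerate}
\item[(a)] The coefficients of $\cC_g$ lie in the ring $\mbQ[C_2,C_4,C_6]$ of quasimodular forms, where $C_2=-\frac1{24}+\sq+\dots$ is the Eisenstein series of weight $2$.
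\item[(b)] The holomorphic anomaly equation holds:
\begin{align*}
\frac{\d\cC_g(\gamma_1,\dots,\gamma_n)}{\d C_2}={}&\gl_*\cC_{g-1}(\gamma_1,\dots,\gamma_n,1,1)+\sum\gl_*\big(\cC_{g_1}(\gamma_{I_1},1)\boxtimes\cC_{g_2}(\gamma_{I_2},1)\big)\\
&-2\sum_j\Big(\int\gamma_j\Big)\psi_j\,\cC_g(\gamma_1,\dots,\gamma_{j-1},1,\gamma_{j+1},\dots,\gamma_n),
\end{align*}
where the first sum runs over the ordered stable splittings of the genus and the markings.
\item[(c)] The degeneration to a cycle of two rational curves expresses $\cC_g(\pt,\pt)$ as a sum over connected graphs with two vertices, each carrying one marking of weight $0$ and a DR cycle. The graphs are weighted by the inverse order of their automorphism groups. An edge between the vertices with weight $k\ne0$ at the first vertex contributes $k/(1-\sq^k)$, and a loop with weights $\pm k$, $k>0$, contributes $k\sq^k/(1-\sq^k)$.
\end{enumerate}
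The class $\cC_g(\pt,\pt,1^n)$ is the pull-back of $\cC_g(\pt,\pt)$, and it vanishes for $g=0$. So it is given by the same graph sum, with $n$ more points of weight $0$ distributed among the vertices. Define
$$
\sE(\ba,\bb)\coloneqq\sum_{g,n}\frac{(i\hbar)^g}{n!}\int_{\oM_{g,n+2}}\cC_g(\pt,\pt,1^n)\,c_{g,n+2}\big(\ba(\psi_1)\otimes\bb(\psi_2)\otimes\otimes_{l=3}^{n+2}\bt(\psi_l)\big).
$$
For operators on the Fock space put $\langle A\rangle\coloneqq\tr(\sq^LA)/\tr(\sq^L)$ and $\langle A;A'\rangle\coloneqq\langle AA'\rangle-\langle A\rangle\langle A'\rangle$. We have $\langle p^\alpha_kp^\beta_{-k}\rangle=i\hbar\,\eta^{\alpha\beta}k/(1-\sq^k)$ for all $k\ne0$. Hence Wick's formula, statement~(c), and the two gluing axioms give
\begin{equation}\label{eq:trace}
i\hbar\,\sE(\ba,\bb)=\langle\sG_\ba;\sG_\bb\rangle .
\end{equation}

\begin{lemma}\label{lemma:closed}
The $1$-form $\ba\mapsto\sE(\ba,(\ell J)_+)$ on the space of the variables $\bt$ is closed.
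\end{lemma}
\begin{proof}
By~\eqref{eq:trace}, this form multiplied by $i\hbar$ is $\ba\mapsto\langle\sG_\ba;\cE\sG\rangle$. By Lemma~\ref{lemma:Euler}, the value of its differential on $(\ba,\bb)$ is
$$
\big\langle\sG_\ba;\sG_\bb+[\widehat\mu,\sG_\bb]\big\rangle-\big\langle\sG_\bb;\sG_\ba+[\widehat\mu,\sG_\ba]\big\rangle .
$$
All the operators here commute with $L$. By the cyclicity of the trace, $\langle[\widehat\mu,\sG_\bb]\rangle=0$ and $\langle\sG_\ba[\widehat\mu,\sG_\bb]\rangle=\langle\widehat\mu\,[\sG_\bb,\sG_\ba]\rangle$. The latter vanishes by~\eqref{eq:commute}. The same holds with $\ba$ and $\bb$ exchanged, and the two remaining terms cancel.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:lambdag}}

Apply to quasimodular forms the linear functional that differentiates with respect to $C_2$ and then sets $\sq=0$. The constant term of $\cC_g$ vanishes if there are two point insertions, or none. So by~(b) the functional takes $\cC_g(\pt,\pt,1^n)$ to
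$$
-2(-1)^g\lambda_g\,(\psi_1+\psi_2-\delta_{1|2}),
$$
where $\delta_{1|2}$ is the sum of the boundary divisors separating the first two markings. Set $\sigma=-i\hbar$. By~\eqref{eq:defect}, the functional takes $\sE(\ba,\bb)$ to $2\omega(z\iota_J(\ba),\iota_J(\bb))$. Since $\ell J=\iota_J((\ell J)_+)$, Lemma~\ref{lemma:closed} shows that the form
$$
\omega(z\,dJ,\ell J)=-\omega(dJ,D_0J)
$$
is closed on $\cL(\int F\,dx)$. Thus $\omega(\xi,D_0\zeta)=\omega(\zeta,D_0\xi)$ for all $\xi,\zeta\in\cT_J$. As $D_0^*=D_2$ and $D_0+D_2=2D_1$, this reads $\omega(D_1\xi,\zeta)=0$. Therefore
\begin{equation}\label{eq:D1}
D_1\cT_J\subset\cT_J .
\end{equation}
For $\xi=\iota_J(\ba)$ we have $(D_1\xi)_+=D_1\ba-F''(\ba,e_\alpha)\eta^{\alpha\beta}\mu e_\beta$. By~\eqref{eq:D1} and $D_1^*=D_1$,
$$
F''((D_1\xi)_+,\bb)=\omega(D_1\xi,\bb)=\omega(\xi,D_1\bb)=F''(\ba,D_1\bb).
$$
This is Equation~\eqref{eq:lambdag}.\qed


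\section{Proof II: from $\lambda_g$ to the double ramification cycle}\label{section:DR}

\subsection{Linear transformations of the Lagrangian}

For $\sum a_i=0$ consider the divisor class
$$
\Theta(a)\coloneqq\frac12\sum_ia_i^2\psi_i-\frac14\sum_{h,I}\Big(\sum_{i\in I}a_i\Big)^2\delta_{h,I},
$$
where the sum runs over the ordered stable splittings. On the locus of curves of compact type it is the pull-back of the theta class of the universal Jacobian, and it is additive under gluing. We have~\cite{Hai13,MW13,GZ14}
\begin{equation}\label{eq:Hain}
\lambda_g\DR_g(a)=\lambda_g\frac{\Theta(a)^g}{g!},\qquad\lambda_g\Theta(a)^{g+1}=0.
\end{equation}
For $\tau\in\mbC$ define
\begin{equation}\label{eq:Gtau}
G^{\sigma,\tau}(\bt)\coloneqq\sum_{g,n}\frac{\sigma^g}{n!}\int dx\int_{\oM_{g,n}}\lambda_g\,e^{\tau\Theta(\d_1,\dots,\d_n)}c_{g,n}\big(\otimes_i\bt(\psi_i)\big).
\end{equation}
Then $G^{\sigma,0}=\int F\,dx$. By~\eqref{eq:Hain}, each genus term of $G^{\eps^2/\tau,\tau}$ is a polynomial in $1/\tau$, and its value at $1/\tau=0$ is the corresponding term of $G$. From now on we write $\cL\coloneqq\cL(G)$.

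\begin{lemma}\label{lemma:Givental}{\ }
\begin{enumerate}
\item We have $\cL(G^{\sigma,\tau})=e^{-\tau z\d_x^2/2}\cL(G^{\sigma,0})$.
\item The set $R\cL$ is given by formula~\eqref{eq:J}, with the functional~\eqref{eq:G} of the theory $c^\kappa$ in place of $\cG$ and with $-z\bv$ in place of $-ze$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the tree level part of Givental's formalism. Let $\rho=\sum_{k\ge1}\rho_kz^k$ be infinitesimally symplectic, where the $\rho_k$ are differential operators with constant coefficients. The graphs of the differentials of a family of functionals $\cG(s)$ are moved by the linear vector field $\rho$, provided that the Hamilton--Jacobi equation holds:
\begin{equation}\label{eq:HJ}
\frac{\d\cG}{\d s}=\sum_k\int\Big(-\sum_{d\ge0}\eta(\cG_{d+k},\rho_kt_d)+\frac12\sum_{i+j=k-1}(-1)^j\eta(\cG_i,\rho_k\cG_j)\Big)dx .
\end{equation}
The derivative of~\eqref{eq:Gtau} in $\tau$ inserts $\Theta$. By the formula for $\Theta$ and the factorization of the integrand on the separating divisors, we get~\eqref{eq:HJ} with $\rho=-z\d_x^2/2$. The operator $e^{\tau\rho}$ fixes $-ze$, so Part~1 follows.

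For Part~2 let $\rho=\log R$. The derivative of $e^{s\rho}.c$ in $s$ is a sum of leg terms, separating edge terms, and a nonseparating edge term. The last one is killed by $\lambda_g$, and the first two give the two sums in~\eqref{eq:HJ}. So $R\cL$ is the graph for the theory $R.c$, with origin at $-zRe$. The translation by $\bT$ replaces the argument $\bt$ of the functional~\eqref{eq:G} by $\bt+\bT$. Indeed, the unstable terms and the corrections to the $\psi$-classes vanish, because $\bT(0)=0$ and $\lambda_1\DR_1(0,\dots,0)=0$. It remains to note that $\bT-zRe=-z\bv$.
\end{proof}

\subsection{Two operators preserving the tangent spaces}

\begin{proposition}\label{proposition:N}
The tangent spaces of $\cL$ are preserved by the operators
$$
N_1\coloneqq z\d_x\qquad\text{and}\qquad N_2\coloneqq D_{3/2}+zx\d_x=D_{1/2}+N_1x .
$$
Moreover, $z^{-1}J\in\cT_J$ for all $J\in\cL$.
\end{proposition}
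\begin{proof}
The tangent spaces of $\cL(G^{\sigma,0})$ are preserved by $x$, since the Hessian has order zero, and by $D_1$, according to~\eqref{eq:D1}. Conjugating by $e^{-\tau z\d_x^2/2}$, we see that the tangent spaces of $\cL(G^{\sigma,\tau})$ are preserved by
$$
x-\tau z\d_x\qquad\text{and}\qquad D_1+\frac\tau2z^2\d_x^2 .
$$
Hence, for $\tau\ne0$, they are preserved by $N_1-x/\tau$ and by
$$
D_1+\frac\tau2z^2\d_x^2-\frac1{2\tau}(x-\tau z\d_x)^2=N_2-\frac{x^2}{2\tau}.
$$
Put $\sigma=\eps^2/\tau$ and fix $\bt$. The two invariance properties are identities for the Hessian, and they are polynomial in $1/\tau$ modulo each power of $\fm$. So they also hold at $1/\tau=0$.

The last claim is the variational derivative of the string equation $\cE_{-1}G=-\frac12\int\eta(t_0,t_0)dx$, where $\cE_{-1}$ is the derivative along $(z^{-1}J)_+$.
\end{proof}

\subsection{The flows and the recursion}

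Let $J(u)\in\cL$ be the point with $\bt=u$. For any constant $\ba\in\cH$ we have, modulo constants,
\begin{equation}\label{eq:Hamiltonians}
\og_\ba=\int\omega(J(u),\ba)\,dx .
\end{equation}
For a constant $\ba\in\cH_+$ and for $b\in V\otimes B$, the tangent vectors at $J(u)$ have the form
$$
\theta_\ba\coloneqq\iota(\ba)=\ba-z^{-1}P_\ba+z^{-2}P^1_\ba+\dots,\qquad\iota(b)=b-z^{-1}\Omega b+\dots,
$$
where the first equation also defines $P_\ba^1$. The vector $N_1\theta_\ba$ is tangent, and its projection to $\cH_+$ is $-\d_xP_\ba$. So $N_1\theta_\ba=-\iota(\d_xP_\ba)$. In other words, along the flow of $\og_\ba$ we have
\begin{equation}\label{eq:flow}
\frac{\d J(u)}{\d t}=-z\d_x\theta_\ba,\qquad\text{and in particular}\qquad\d_xP^1_\ba=\Omega\,\d_xP_\ba .
\end{equation}
The operator $R$ commutes with $N_1$. Hence, by Lemma~\ref{lemma:Givental}, formulas~\eqref{eq:Hamiltonians} and~\eqref{eq:flow} also hold for the dual theory, with the point $J^\kappa(w)\in R\cL$ and the tangent vectors $\theta^\kappa_\ba$. As the right-hand side of the first equation in~\eqref{eq:flow} is a total derivative, the Hamiltonians $\og^\kappa_\ba$ commute.

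\begin{proposition}\label{proposition:recursion}
We have $K_2P_\ba=\d_xP_{D_{3/2}\ba}$ for all constant $\ba\in\cH$.
\end{proposition}
\begin{proof}
Let $\ba\in\cH_+$ and $M\coloneqq\frac12+\mu+x\d_x$. Then
$$
N_2\theta_\ba=D_{3/2}\ba-MP_\ba+z^{-1}\big((M-1)P^1_\ba-UP_\ba\big)+\dots.
$$
This vector is tangent, so it is equal to $\theta_{D_{3/2}\ba}-\iota(MP_\ba)$. The coefficients of $z^{-1}$ give
$$
P_{D_{3/2}\ba}=\Omega MP_\ba+(1-M)P^1_\ba+UP_\ba .
$$
Apply $\d_x$, and use~\eqref{eq:flow} and the identity $\d_x(1-M)=(\frac12-\mu-\d_xx)\d_x$. The right-hand side becomes $K_2P_\ba$.

For $\ba=z^{-1}b$ with $b\in V$ we have $P_\ba=b$, and both sides are equal to $\d_x\Omega(\frac12+\mu)b$. For lower powers of $z$ both sides vanish.
\end{proof}

It follows that the functionals $\og_\ba$ commute with respect to $K_2$ as well as $K_1$.


\section{Proof III: the duality and the quantization}\label{section:duality}

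\subsection{Construction of the Miura transformation}

We write $\xi\equiv\xi'$ if $\xi-\xi'\in\kappa\,\d_x\cH(B)$. Put
$$
\widetilde W\coloneqq zWz^{-1}=\exp\big(f(D_{1/2})z^{-1}\big).
$$
The next lemma says that $\widetilde W$ preserves $\cL$ up to total derivatives. The differential equations in $s$ below have right-hand sides divisible by $\kappa$. So they have unique solutions, which are polynomial in $s$ modulo each power of $\fm$.

\begin{lemma}\label{lemma:transport}
For any $J\in\cL$ there is a point $\widetilde J\in\cL$ such that $\widetilde J\equiv\widetilde WJ$. If $\eps=0$, then $\widetilde W\cL=\cL$ and $D_{1/2}\cT_J\subset\cT_J$.
\end{lemma}
\begin{proof}
The operator $H^1_J\coloneqq[H_J,x]$ is a differential operator with coefficients in $B$. For $\xi=\iota_J(\ba)$ we have $\iota_J(x\ba)=x\xi+H^1_J\ba$. By Proposition~\ref{proposition:N}, the vector
$$
\widetilde D_J\xi\coloneqq D_{1/2}\xi-z\d_xH^1_J\ba=N_2\xi-N_1\iota_J(x\ba)
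$$
is tangent to $\cL$, and the middle expression shows that it does not involve $x$. So $\widetilde D_J$ is an endomorphism of $\cT_J$ that differs from $D_{1/2}$ by a total derivative. Since $z^{-1}J\in\cT_J$ and $D_{1/2}$ commutes with $\d_x$, we obtain a vector field on $\cL$ of the form
$$
f(\widetilde D_J)z^{-1}J=f(D_{1/2})z^{-1}J-\kappa\,\d_xh(J),\qquad h(J)\in\cH(B).
$$
Let $J(s)$ be its trajectory with $J(0)=J$. Variation of constants gives
$$
J(1)=\widetilde WJ-\kappa\,\d_x\int_0^1\widetilde W^{1-s}h(J(s))\,ds,
$$
so we can take $\widetilde J=J(1)$. If $\eps=0$, then $H^1_J=0$. In this case $\widetilde D_J=D_{1/2}$, $h=0$, and $\widetilde W$ is the time one flow of a vector field on $\cL$.
\end{proof}

\begin{lemma}\label{lemma:slice}
Let $J\in\cL$ be congruent to an element of $-ze+z\cH_-(B)$. Then $J\equiv J(u)$ for some $u\in V\otimes\fm$.
\end{lemma}
\begin{proof}
The coordinates of $J$ satisfy $\sum_{d\ge1}t_dz^d=z\d_x\bb$ for some $\bb\in\kappa\cH_+(B)$. Fix $\bb$ and consider the vector field $J'\mapsto-N_1\iota_{J'}(\bb)$, which is tangent to $\cL$. It is a total derivative divisible by $\kappa$, and its part with positive powers of $z$ is $-z\d_x\bb$. So its time one flow takes $J$ to a congruent point with $t_d=0$ for all $d\ge1$.
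\end{proof}

Now let $B$ be the completed algebra of differential polynomials in $w$ over $\Bbbk[[\eps,\kappa]]$. Apply Lemma~\ref{lemma:transport} to the point $R^{-1}J^\kappa(w)\in\cL$. We get a point of $\cL$ congruent to
$$
\widetilde WR^{-1}J^\kappa(w)=z\Phi z^{-1}J^\kappa(w).
$$
We have $z^{-1}J^\kappa(w)\in-\bv+\cH_-$ and $\Phi(\bv+\cH_-)=e+\cH_-$. Hence Lemma~\ref{lemma:slice} applies, and it produces $u=w+O(\kappa)$ and $\mathbf k\in\kappa\cH(B)$ such that
\begin{equation}\label{eq:main}
J(u)=z\Phi z^{-1}J^\kappa(w)+\d_x\mathbf k .
\end{equation}
The operator $H_J$ has standard degree $0$, and $H^1_J$ has standard degree $-1$. So $h$, $\bb$, and $\mathbf k$ have degree $-1$, while $u$ has degree $0$. Therefore $w\mapsto u$ is a Miura transformation, and $\mathbf k$ vanishes at $\eps=0$.

The adjoint of $z\Phi z^{-1}$ is $\Psi^{-1}$. Pairing~\eqref{eq:main} with $\Psi\ba$ and integrating, we get $\og_{\Psi\ba}[u]=\og^\kappa_\ba[w]$ by~\eqref{eq:Hamiltonians}. This proves Part~2 of Theorem~\ref{theorem:duality}.

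\subsection{A rigidity lemma}

Let $P^0_\ba\coloneqq P_\ba|_{\eps=0}$. The genus $0$ topological recursion relation says that
\begin{equation}\label{eq:TRR}
\frac{\d P^0_\ba}{\d u^\alpha}=e_\alpha\circ P^0_{z^{-1}\ba}.
\end{equation}

\begin{lemma}\label{lemma:rigidity}
Consider differential polynomials in $u$ that do not depend on $\eps$.
\begin{enumerate}
\item A matrix differential operator that annihilates all the $P^0_\ba$ is zero.
\item Let $Y$ be a $V$-valued differential polynomial of degree $k\ge2$. If $\int\eta(P^0_\ba,Y)dx=0$ for all $\ba$, then $Y=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define an invertible matrix series $S$ by $Sb\coloneqq\sum_{d\ge-1}\zeta^{d+1}P^0_{z^db}$, $b\in V$. By~\eqref{eq:TRR}, $\d_xS=\zeta(u_x\circ)S$. So for an operator $A=\sum_{j\le m}A_j\d_x^j$ the matrix $(AS)S^{-1}$ is a polynomial in $\zeta$ of degree at most $m$, and the coefficient of $\zeta^m$ is $A_m(u_x\circ)^m$. Choose the basis so that $e_1=e$. Then the matrix $u_x\circ$ is equal to $u^1_x$ plus a matrix that does not depend on $u^1_x$. Hence it is not a zero divisor, and Part~1 follows.

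For Part~2, let $A=\sum_{j\le m}Y_j\d_x^j$ be the linearization of $Y$, and let $A^\dagger$ be its formal adjoint. The variational derivative of the equation $\int\eta(Sb,Y)dx=0$ is
$$
(A^\dagger S)S^{-1}+\zeta\,(Y\circ)=0.
$$
If $m\ge2$, the coefficient of $\zeta^m$ gives $Y_m=0$. So $Y$ depends only on $u$ and $u_x$. The coefficient of $\zeta$ then gives $(Y\circ)=Y_1^*(u_x\circ)$, or, after taking adjoints, $(Y\circ)=(u_x\circ)Y_1$. Apply both sides to $u_x$. Since $Y_1u_x=kY$ by Euler's formula, we get $(k-1)\,u_x\circ Y=0$. Hence $Y=0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{theorem:duality}}

Let $K'$ be the image of the operator $\d_x$ under the Miura transformation $w\mapsto u$, and put $\Delta\coloneqq K'-K_1-\kappa K_2$. By Part~2, the flow of $\og^\kappa_\ba$ is $u_t=K'P_{\Psi\ba}$. On the other hand, Proposition~\ref{proposition:recursion} and~\eqref{eq:Phi} give
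\begin{equation}\label{eq:pencil}
(K_1+\kappa K_2)P_{\Psi\ba}=\d_xP_{\Phi\ba}.
\end{equation}

First let $\eps=0$. By Lemma~\ref{lemma:transport}, the linear map $z\Phi z^{-1}=\widetilde WR^{-1}$ takes $R\cL$ to $\cL$, and by~\eqref{eq:main} it takes $J^\kappa(w)$ to $J(u)$. So it identifies the tangent spaces at these two points. The second formula in~\eqref{eq:Phi} and the inclusion $D_{1/2}\cT_J\subset\cT_J$ show that $\Phi$ does the same. Since $\Phi$ preserves $\cH_-$, we get $\Phi\theta^\kappa_\ba=\theta_{(\Phi\ba)_+}$ for $\ba\in\cH_+$. By~\eqref{eq:flow}, along the flow of $\og^\kappa_\ba$ we have
$$
\frac{\d J(u)}{\d t}=-z\Phi z^{-1}\,z\d_x\theta^\kappa_\ba=-z\d_x\theta_{(\Phi\ba)_+}.
$$
The coefficient of $z^0$ gives
\begin{equation}\label{eq:genus0}
K'P_{\Psi\ba}=\d_xP_{\Phi\ba}\qquad\text{at }\eps=0.
\end{equation}
For $\ba\in\cH_-$ this also holds, since both sides vanish. The operator $\Psi$ is invertible, so~\eqref{eq:pencil}, \eqref{eq:genus0}, and Part~1 of Lemma~\ref{lemma:rigidity} give $\Delta|_{\eps=0}=0$.

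Now suppose that $\Delta=\eps^m\Delta_m+O(\eps^{m+1})$ with $m>0$. The functionals $\og_\ba$ commute with respect to each of the operators $K'$, $K_1$, and $K_2$. Therefore $\int\eta(P^0_\ba,\Delta_mP^0_\bb)dx=0$ for all $\ba$ and $\bb$. The differential polynomial $\Delta_mP^0_\bb$ has degree $m+1\ge2$, so it vanishes by Part~2 of Lemma~\ref{lemma:rigidity}. By Part~1 of that lemma, $\Delta_m=0$. Thus $\Delta=0$, which proves Part~1 of the theorem.

For Part~3 let $\eps=0$ again. The statement about the metric is the leading term of Part~1. Let $b\in V$, viewed as a constant vector field in the coordinates $w$. It is the gradient of the function $\eta(w,b)$ for the dual metric. By Part~2 with $\ba=z^{-1}b$, the gradient of the same function for the original metric is $P^0_{z^{-1}\Phi b}$. Hence
$$
b=(e+\kappa E)\circ P^0_{z^{-1}\Phi b}.
$$
The flow of $\og^\kappa_b$ is $w_t=b\star w_x$, where $\star$ is the genus $0$ product of $c^\kappa$. By~\eqref{eq:genus0} and~\eqref{eq:TRR}, in the coordinates $u$ this flow is
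$$
u_t=P^0_{z^{-1}\Phi b}\circ u_x=(e+\kappa E)^{-1}\circ b\circ u_x.
$$
This proves Part~3.\qed

\subsection{Proof of Theorem~\ref{theorem:quantization}}

The theory $c^\kappa$ is a CohFT without unit, so the functionals $\oG^\kappa_\ba$ commute, as explained after~\eqref{eq:commute}. By Theorem~\ref{theorem:duality}, the variables $w$ are Darboux coordinates for $K_1+\kappa K_2$, and at $\hbar=0$ the functional $\oG^\kappa_{\Psi^{-1}\ba}$ is equal to $\og_\ba[u]$. This proves the first statement.

Let $c$ be graded. Assign the following weights:
$$
\begin{array}{c|c|c|c|c|c|c|c|c}
z&e_\alpha&t^\alpha_d&x&\eps^2&\hbar&\kappa&Q^\beta&u^\alpha,\ w^\alpha\\\hline
1&q_\alpha&1-q_\alpha-d&0&1-\delta&2-\delta&-1&c_1\cdot\beta&1-q_\alpha
\end{array}
$$
where $Q^\beta$ are the Novikov monomials. Then $J$, $U$, $D_s$, and $N_1$ have weight $1$, while $W$, $R$, $\Phi$, $H_J$, and $H^1_J$ have weight $0$. So the Miura transformation, its inverse, and the quantum Hamiltonians are homogeneous. In each of them the coefficient of a monomial in $Q$, $\eps$, $\hbar$, and the fields involves a single power of $\kappa$. Since the construction converges $\kappa$-adically, each identity between these coefficients has finitely many terms. So all the identities remain true when $\kappa$ is given a complex value. For $\kappa=-1/\lambda$ we have $K_1+\kappa K_2=\kappa(K_2-\lambda K_1)$, and the constant factor is absorbed by rescaling $w$ and $\hbar$.\qed


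\section{Explicit examples}\label{section:examples}

\subsection{The dual theory for $r=0$}\label{subsection:closed}

\begin{proposition}
If $r=0$, then
$$
R^{-1}(z)=\exp\left(\sum_{m\ge1}\frac{B_{m+1}(\mu+\frac12)-B_{m+1}(0)}{m(m+1)}(\kappa z)^m\right),\qquad\bv=\frac{e}{1-\frac{1-\delta}2\kappa z},
$$
where $B_m(y)$ are the Bernoulli polynomials.
\end{proposition}
\begin{proof}
Since $U=0$, the exponent of $W$ raises the order in $z$. Therefore $R^{-1}b=zW^{-1}z^{-1}b$ for $b\in V$, and $\bv=RW^{-1}e$. The coefficients of $W^{-1}z^ke_\alpha$ are polynomials in $\mu_\alpha$, so we may assume that $\mu_\alpha$ is generic with large real part.

Put $\beta\coloneqq k+\mu_\alpha+\frac32$. The map $z^ke_\alpha\mapsto y^{\beta-1}/\Gamma(\beta)$ turns $D_{3/2}$ and $z^{-1}$ into $y$ and $\d_y$, and it turns $W^{-1}$ into the substitution $y\mapsto(e^{\kappa y}-1)/\kappa$. Its inverse is the Laplace transform multiplied by $z^{-\mu_\alpha-3/2}$. Euler's beta integral gives the asymptotic expansion
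$$
W^{-1}z^ke_\alpha\sim\nu^\beta\,\frac{\Gamma(\nu+1-\beta)}{\Gamma(\nu+1)}\,z^ke_\alpha,\qquad\nu=\frac1{\kappa z}.
$$
For $k=-1$ Stirling's series gives the formula for $R^{-1}$. The ratio of the scalar factors for $k=0$ and $k=-1$ is $\nu/(\nu-\mu_\alpha-\frac12)$. Since $\mu e=-\frac\delta2e$, this gives the formula for $\bv$.
\end{proof}

\subsection{The trivial cohomological field theory}

Here $\mu=U=\delta=0$, the DR hierarchy is the KdV hierarchy, and $K_2=u\d_x+\frac12u_x+\frac{\eps^2}8\d_x^3$. By Mumford's formula, $c^\kappa$ is the translation of the triple Hodge class
$$
\Lambda(\kappa)^2\Lambda(-\kappa/2)
$$
by the series $-\kappa z^2/(2-\kappa z)$. So Theorem~\ref{theorem:quantization} quantizes the KdV hierarchy with respect to the Virasoro bracket by integrals of four Hodge classes over the DR cycle. We do not compare the resulting Hamiltonians with those of~\cite{BLZ96}.

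Let us check Theorem~\ref{theorem:duality} modulo $\kappa^2$. We have $\Psi e=(1-2\kappa z)e$. The integrals over $\oM_{0,4}$ and $\oM_{1,3}$ give
$$
\og^\kappa_e=\int\left(\frac{w^2}2-\frac{\kappa w^3}{12}+\frac{\kappa\eps^2}{48}w_x^2\right)dx,\qquad\text{while}\qquad\og_{\Psi e}=\int\left(\frac{u^2}2-2\kappa\Big(\frac{u^3}6+\frac{\eps^2}{24}uu_{xx}\Big)\right)dx.
$$
The only Miura transformation of the right weight that identifies these two functionals is
$$
u=w+\kappa\left(\frac{w^2}4+\frac{\eps^2}{16}w_{xx}\right).
$$
It indeed takes $\d_x$ to $\d_x+\kappa\big(u\d_x+\frac12u_x+\frac{\eps^2}8\d_x^3\big)$.

\subsection{Two classical formulas for Hodge integrals}

For the trivial CohFT the right-hand side of~\eqref{eq:lambdag} vanishes and $D_1z^d=(d+1)z^{d+1}$. So Theorem~\ref{theorem:lambdag} says that the number
$$
d_1!\cdots d_n!\int_{\oM_{g,n}}\lambda_g\psi_1^{d_1}\cdots\psi_n^{d_n},\qquad\sum d_i=2g-3+n,
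$$
depends only on $g$ and $n$. This is the $\lambda_g$ formula~\cite{FP03}.

The degree zero theory of $\mathbb{CP}^1$ is homogeneous with $\delta=1$ and $r=0$. Its class with only unit insertions is $\pm2\lambda_{g-1}$, and its class with one point insertion is $\pm\lambda_g$. Take all the insertions in~\eqref{eq:lambdag} to be $z^de$ with $d\ge1$. On the right-hand side one factor contains the point class. It vanishes in positive genus because $\lambda_g^2=0$, and in genus $0$ for dimension reasons. Since $D_1z^de=(d+\frac12)z^{d+1}e$, the number
$$
\prod_i(2d_i-1)!!\int_{\oM_{g,n}}\lambda_g\lambda_{g-1}\psi_1^{d_1}\cdots\psi_n^{d_n},\qquad d_i\ge1,\quad\sum d_i=g-2+n,
$$
depends only on $g$ and $n$. Together with the dilaton equation, this is Faber's formula~\cite{Fab99,GP98}.

\subsection{Partial cohomological field theories}

The DR hierarchy and the operator~\eqref{eq:K2} make sense without the nonseparating gluing axiom, and the extension of the conjecture of~\cite{BRS21} to such partial CohFTs is considered in~\cite{CMS26}. Our proof uses this axiom in~\eqref{eq:trace}. The following example shows that it cannot be dropped.

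Let $V=\mbC[a,b]/(a^2,b^2)$ with $\deg a=1$ and $\deg b=-1$. Let $c_{g,n}(v_1\otimes\dots\otimes v_n)$ be the coefficient of $ab$ in the product $v_1\cdots v_n$. This is a homogeneous partial CohFT with $\delta=0$ and $r=0$, and $\mu$ is a derivation of $V$. For $\ba=a$, $\bb=b$, and $\bt=0$, the coefficient of $\sigma$ in~\eqref{eq:lambdag} is $\frac1{12}$ on the left and $0$ on the right.

The hierarchy of this theory is the $V$-valued KdV hierarchy. The operator~\eqref{eq:K2} is the second KdV operator plus $u_x\mu-\mu(u)\d_x$. Since $P_{ze}=\frac{u^2}2+\frac{\eps^2}{12}u_{xx}$, we get
$$
K_2P_{ze}-\frac52\,\d_xP_{z^2e}=\frac{\eps^2}{12}\big(u_x\,\mu(u_{xx})-\mu(u)\,u_{xxx}\big)\ne0.
$$
So the recursion of Proposition~\ref{proposition:recursion} fails for this homogeneous partial CohFT.


\begin{thebibliography}{BSSZ15}

\bibitem[Ale21]{Ale21} A.~Alexandrov. \emph{KP integrability of triple Hodge integrals. I. From Givental group to hierarchy symmetries}. Commun. Number Theory Phys. 15 (2021).

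\bibitem[BLZ96]{BLZ96} V.~Bazhanov, S.~Lukyanov, A.~Zamolodchikov. \emph{Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz}. Comm. Math. Phys. 177 (1996).

\bibitem[BLS24]{BLS24} X.~Blot, D.~Lewa\'nski, S.~Shadrin. \emph{On the strong DR/DZ equivalence conjecture}. Preprint (2024).

\bibitem[BSS25]{BSS25} X.~Blot, A.~Sauvaget, S.~Shadrin. \emph{The master relation for polynomiality and equivalences of integrable systems}. Bull. Lond. Math. Soc. 57 (2025).

\bibitem[BB21]{BB21} O.~Brauer, A.~Buryak. \emph{The bihamiltonian structures of the DR/DZ hierarchies at the approximation up to genus one}. arXiv:2107.06076.

\bibitem[BCR12]{BCR12} A.~Brini, G.~Carlet, P.~Rossi. \emph{Integrable hierarchies and the mirror model of local $\mathbb{CP}^1$}. arXiv:1105.4508.

\bibitem[Bur15]{Bur15} A.~Buryak. \emph{Double ramification cycles and integrable hierarchies}. Comm. Math. Phys. 336 (2015).

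\bibitem[BR16]{BR16} A.~Buryak, P.~Rossi. \emph{Double ramification cycles and quantum integrable systems}. Lett. Math. Phys. 106 (2016).

\bibitem[BR24]{BR24} A.~Buryak, P.~Rossi. \emph{Bihamiltonian structure of the DR hierarchy in the semisimple case}. arXiv:2408.12397.

\bibitem[BRS21]{BRS21} A.~Buryak, P.~Rossi, S.~Shadrin. \emph{Towards a bihamiltonian structure for the double ramification hierarchy}. Lett. Math. Phys. 111 (2021), arXiv:2007.00846.

\bibitem[BSSZ15]{BSSZ15} A.~Buryak, S.~Shadrin, L.~Spitz, D.~Zvonkine. \emph{Integrals of $\psi$-classes over double ramification cycles}. Amer. J. Math. 137 (2015).

\bibitem[CMS26]{CMS26} G.~Carlet, D.~Makris, S.~Shadrin. \emph{Lifts of partial cohomological field theories and examples of bi-Hamiltonian structures in the non-semisimple case}. arXiv:2607.22084.

\bibitem[CG07]{CG07} T.~Coates, A.~Givental. \emph{Quantum Riemann--Roch, Lefschetz and Serre}. Ann. of Math. 165 (2007).

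\bibitem[Dub04]{Dub04} B.~Dubrovin. \emph{On almost duality for Frobenius manifolds}. Amer. Math. Soc. Transl. Ser.~2, 212 (2004).

\bibitem[DZ01]{DZ01} B.~Dubrovin, Y.~Zhang. \emph{Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov--Witten invariants}. arXiv:math/0108160.

\bibitem[Fab99]{Fab99} C.~Faber. \emph{A conjectural description of the tautological ring of the moduli space of curves}. In: Moduli of Curves and Abelian Varieties, Vieweg, 1999.

\bibitem[FP03]{FP03} C.~Faber, R.~Pandharipande. \emph{Hodge integrals, partition matrices, and the $\lambda_g$ conjecture}. Ann. of Math. 157 (2003).

\bibitem[FF96]{FF96} B.~Feigin, E.~Frenkel. \emph{Integrals of motion and quantum groups}. Lecture Notes in Math. 1620, Springer, 1996.

\bibitem[GP98]{GP98} E.~Getzler, R.~Pandharipande. \emph{Virasoro constraints and the Chern classes of the Hodge bundle}. Nuclear Phys. B 530 (1998).

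\bibitem[Giv04]{Giv04} A.~Givental. \emph{Symplectic geometry of Frobenius structures}. In: Frobenius Manifolds, Vieweg, 2004.

\bibitem[GZ14]{GZ14} S.~Grushevsky, D.~Zakharov. \emph{The double ramification cycle and the theta divisor}. Proc. Amer. Math. Soc. 142 (2014).

\bibitem[Hai13]{Hai13} R.~Hain. \emph{Normal functions and the geometry of moduli spaces of curves}. In: Handbook of Moduli, Vol.~I, International Press, 2013.

\bibitem[LWZ21]{LWZ21} S.-Q.~Liu, Z.~Wang, Y.~Zhang. \emph{Linearization of Virasoro symmetries associated with semisimple Frobenius manifolds}. Preprint (2021).

\bibitem[MW13]{MW13} S.~Marcus, J.~Wise. \emph{Stable maps to rational curves and the relative Jacobian}. Preprint (2013).

\bibitem[OP18]{OP18} G.~Oberdieck, A.~Pixton. \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}. Invent. Math. 213 (2018), arXiv:1706.10100.

\bibitem[OkP06]{OkP06} A.~Okounkov, R.~Pandharipande. \emph{Gromov--Witten theory, Hurwitz theory, and completed cycles}. Ann. of Math. 163 (2006).

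\bibitem[PPZ15]{PPZ15} R.~Pandharipande, A.~Pixton, D.~Zvonkine. \emph{Relations on $\oM_{g,n}$ via $3$-spin structures}. J. Amer. Math. Soc. 28 (2015).

\bibitem[Wan24]{Wan24} X.~Wang. \emph{Hodge integrals and $\lambda_g$ conjecture with target varieties}. arXiv:2412.05287.

\bibitem[YZ21]{YZ21} D.~Yang, Q.~Zhang. \emph{On the Hodge--BGW correspondence}. Preprint (2021).

\end{thebibliography}

\end{document}
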